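\documentclass[a4paper,11pt]{article}
\title{\bf{Birational Calabi-Yau 3-folds and the category of D2-branes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{exam}[thm]{Example}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\lr}{\longrightarrow}
\newcommand{\good}{\mathrm{good}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}

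\begin{document}
\maketitle

\begin{abstract}
We prove that two Calabi-Yau 3-folds are birational if and only if
their categories of D2-branes, i.e.\ of complexes of coherent sheaves
supported in dimension at most one, are equivalent. So BPS state
counts are invariants of this category, although they are not
invariants of the whole derived category. More generally, for
$1\le d<\dim X$ the category of complexes supported in dimension at most
$d$ determines a normal projective variety $X$ outside a subset of
dimension at most $d$. If $X$ is smooth and $d=1$, it determines $X$ itself,
except in dimension three, where the ambiguity is exactly given by flops.
We assume neither positivity of the canonical bundle nor the
existence of a Fourier-Mukai kernel.
\end{abstract}

\section{Introduction}
For a projective variety $X$ and an integer $d\ge 0$, we set
$$\dD_X^d=\{E\in D^b(\Coh(X))\mid \dim\Supp(E)\le d\},
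\qquad \dD_X=\dD_X^1.$$
In string theory, the objects of $\dD_X$ are bound states of D2-branes
and D0-branes. We start from the following known result.

\begin{thm}[\cite{Br}, \cite{Ch}, {\cite[Proposition 5.2]{To}}]\label{first}
A birational map $W\dashrightarrow X$ of Calabi-Yau 3-folds gives rise to
an equivalence $D^b(\Coh(W))\to D^b(\Coh(X))$ which takes $\dD_W$ onto
$\dD_X$.
\end{thm}

Toda~\cite{To} defined motivic Gopakumar-Vafa invariants $n_g^{\beta}(X)$ by
counting semistable objects of $\dD_X$, and deduced their birational
invariance from the equivalence $\dD_W\to\dD_X$. One would like to know
whether such counts belong to the category whose objects are counted,
and whether this category has symmetries which birational geometry does
not explain. This leads to the following question.

\begin{question}\label{quest}
For which pairs of varieties are the categories $\dD_W$ and $\dD_X$
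equivalent?
\end{question}

The purpose of this paper is to answer Question~\ref{quest} for all
smooth projective varieties of dimension at least two.

\subsection{Derived categories and birational geometry}
The whole derived category does not determine the birational class.
The Pfaffian and Grassmannian Calabi-Yau 3-folds are derived equivalent,
but they are not birational and their curve counts differ~\cite{BC},
\cite{Ro}. There are even derived equivalent, non-birational Calabi-Yau
3-folds in one deformation family~\cite{BCP}, \cite{OR}. Also birational,
derived equivalent varieties need not be K-equivalent~\cite{Ue}.
Lieblich and Olsson~\cite{LO} asked which additional conditions on a
derived equivalence force birationality.

The general positive results require positivity of the canonical bundle.
Bondal and Orlov~\cite{BO2} reconstructed $X$ when $K_X$ or $-K_X$ is
ample, and Ballard~\cite{Bal} extended this to Gorenstein varieties.
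Kawamata~\cite{Ka} obtained a K-equivalence when $K_X$ or $-K_X$ is big,
by studying the support of the kernel provided by Orlov's
theorem~\cite{Or}.

Support conditions have been considered in two other ways.
Meinhardt and Partsch~\cite{MP}, and Calabrese and Pirisi~\cite{CP},
recovered birational information from the \textit{quotient} of the abelian
category $\Coh(X)$ by the sheaves of small support. Lombardi~\cite{Lo}
studied complexes supported on one fixed closed subset, assuming
that $\pm K_X$ is ample on it or that some skyscraper sheaf is preserved.

\subsection{Main result}
Our answer to Question~\ref{quest} is as follows.

\begin{thm}\label{result}
Let $W$ and $X$ be smooth projective varieties with $\dim W\ge 2$.
Then $\dD_W$ and $\dD_X$ are equivalent if and only if either
$W\cong X$, or $W$ and $X$ are 3-folds connected by a sequence of flops.

In particular, two Calabi-Yau 3-folds $W$ and $X$ are birational if and
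only if $\dD_W$ and $\dD_X$ are equivalent.
\end{thm}

Thus K-equivalence of smooth projective 3-folds has an exact categorical
description. We deduce Theorem~\ref{result} from the following theorem,
which allows singularities and supports of any dimension.

\begin{thm}\label{general}
Let $W$ and $X$ be normal projective varieties, let $1\le d<\dim W$, and
let $\Phi\colon\dD_W^d\to\dD_X^d$ be an equivalence.

(i) There is a birational map $\phi\colon W\dashrightarrow X$ such that
$\Phi(\oO_w)$ is a shift of $\oO_{\phi(w)}$ for a Zariski dense set of
points $w$. It restricts to an isomorphism between open subsets whose
complements have dimension at most $d$.

(ii) If $W$ and $X$ have Gorenstein canonical singularities, then $\phi$
is a K-equivalence.

(iii) If $W$ and $X$ are $\mathbb{Q}$-factorial and $\dim W\ge 2d+2$,
then $\phi$ is an isomorphism.
\end{thm}

The inequalities on $d$ are sharp. (cf.~Remark~\ref{sharp}.)
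For BPS state counting we obtain the following.

\begin{cor}\label{bps}
Let $W$ and $X$ be Calabi-Yau 3-folds. Any equivalence
$\Phi\colon\dD_W\to\dD_X$ determines a birational map $\phi$, and
$$n_g^{\beta}(W)=n_g^{\phi_{\ast}\beta}(X)$$
for all $g\ge 0$ and $\beta\in N_1(W)$. For $W=X$, the assignment
$\Phi\mapsto\phi$ is a surjective homomorphism $\Aut(\dD_X)\to\Bir(X)$.
\end{cor}

In the same way, the flop formula of Li and Ruan~\cite{LR} shows that
$\dD_X$ determines the Gromov-Witten theory of $X$ up to its transformation
under flops.

We do not prove a converse of Theorem~\ref{general} for $d\ge 2$. This
would require the construction of equivalences from higher dimensional
K-equivalences, as in the conjecture of Bondal, Orlov and Kawamata.
Nor do we compare the sheaf theoretic counts with Gromov-Witten invariants.

\subsection{Strategy of the proof of Theorem~\ref{general}}
The two usual tools are not available. On a Calabi-Yau variety the Serre
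functor is a shift, so it does not distinguish skyscraper sheaves.
Moreover an autoequivalence of $\dD_X$ need not have a Fourier-Mukai kernel,
and need not even respect numerical equivalence.
(cf.~Example~\ref{nonFM}.)

Instead we consider the set
$$R=\{(w,x)\in W\times X\mid \Hom^{\ast}(\Phi(\oO_w),\oO_x)\neq 0\}.$$
We do not know that $R$ is algebraic. However, $R$ and its transpose
take closed subsets of dimension at most $d$ to closed subsets of dimension
at most $d$. A dimension count along a flag of subvarieties then shows that
many skyscraper sheaves go to shifts of skyscraper sheaves.
(cf.~Proposition~\ref{exist}.) Next we show that the resulting map of
points is algebraic along curves, and that its limits stay in $R$.
(cf.~Proposition~\ref{curve}.) Finally we use the uncountability of $\CC$
to find the graph of a birational map inside $R$.
(cf.~Proposition~\ref{graph}.) The last step is in the spirit of Palais's
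theorem on separately polynomial functions~\cite{Pa}.

Section~\ref{review} recalls some facts on supports. Section~\ref{corr}
studies the set $R$, and Section~\ref{map} constructs the birational map.
The main results are proved in Section~\ref{proofs}, and
Section~\ref{tech} contains the proofs of some standard lemmas.

\subsection{Terminology used in this paper}
Varieties are integral schemes of finite type over $\CC$, and points are
closed points. A Calabi-Yau 3-fold is a smooth projective 3-fold with trivial
canonical bundle. We write $D(X)=D^b(\Coh(X))$ and
$\Hom^{\ast}(E,F)=\bigoplus_i\Hom(E,F[i])$. The space $N_1(X)$ of numerical
curve classes, the map $\phi_{\ast}$ and the invariants $n_g^{\beta}$ are
as in~\cite{To}.

By an \textit{equivalence} we mean a $\CC$-linear equivalence which commutes
with the shift functor. We never use that it preserves distinguished
triangles. The equivalences given by flops are exact, so
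Theorem~\ref{result} also holds for equivalences of triangulated categories.

A birational map $W\dashrightarrow X$ of normal Gorenstein projective
varieties is a \textit{K-equivalence} if $p^{\ast}K_W=q^{\ast}K_X$. Here $p$
and $q$ are the projections from the normalization of its graph, and $K_W$,
$K_X$ are the divisors of the same rational top form.

Unless stated otherwise, a curve is a closed one dimensional subvariety.
We often use that any two points of a projective variety of positive
dimension lie on a curve~\cite[Section 6]{Mu}.

\section{Review of supports and point objects}\label{review}
Let $X$ be a projective variety. For $E\in D(X)$ and $x\in X$, we denote
by $E|_x$ the derived fiber of $E$ at $x$. By adjunction there is an
isomorphism, natural in $E$,
\begin{align}\label{fiber}
H^j(E|_x)^{\vee}\cong\Hom(E,\oO_x[-j]).
\end{align}
Let $P_x\in D(X)$ be the Koszul complex of a set of generators of the ideal
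of $x$ in an affine neighborhood, extended by zero. It is a perfect complex
with support $\{x\}$. The next two lemmas are standard. Since $X$ may be
singular, we give their proofs in Section~\ref{tech}.

\begin{lem}\label{supp}
(i) For $E\in D(X)$, each of the following conditions is equivalent to
$x\in\Supp(E)$:
$$\Hom^{\ast}(E,\oO_x)\neq0,\qquad \Hom^{\ast}(\oO_x,E)\neq0,\qquad
\Hom^{\ast}(P_x,E)\neq 0.$$

(ii) For a closed subset $Z\subset X$, there is a coherent sheaf $G_Z$
with support $Z$ such that, for all $E\in D(X)$,
$$\Hom^{\ast}(G_Z,E)=0\quad\Longleftrightarrow\quad
Z\cap\Supp(E)=\emptyset.$$
\end{lem}

\begin{lem}[cf.~{\cite[Proposition 2.2]{BO2}}]\label{point}
Suppose that $E\in D(X)$ satisfies $\End(E)=\CC$ and $\Hom(E,E[i])=0$ for
$i<0$. Then $\Supp(E)$ is non-empty and connected. If $\Supp(E)=\{x\}$,
then $E$ is a shift of $\oO_x$.
\end{lem}

\section{The correspondence defined by an equivalence}\label{corr}
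In this section and the next, we fix $W$, $X$, $d$ and $\Phi$ as in
Theorem~\ref{general}, and set $n=\dim W$.

\subsection{Generalities}
Let $R\subset W\times X$ be the set of pairs $(w,x)$ such that
$$\Hom^{\ast}(\Phi(\oO_w),\oO_x)\cong
\Hom^{\ast}(\oO_w,\Phi^{-1}(\oO_x))$$
is non-zero. For subsets $Z\subset W$ and $T\subset X$ we set
\begin{align*}
R(Z)&=\{x\in X\mid (w,x)\in R\mbox{ for some }w\in Z\},\\
R^t(T)&=\{w\in W\mid (w,x)\in R\mbox{ for some }x\in T\}.
\end{align*}
Lemma~\ref{supp} (i) gives
\begin{align}\label{sym}
R(w)=\Supp\Phi(\oO_w),\qquad R^t(x)=\Supp\Phi^{-1}(\oO_x).
\end{align}
In particular the correspondence defined by $\Phi^{-1}$ is the transpose
of $R$.

\begin{lem}\label{closed}
If $Z\subset W$ is closed of dimension at most $d$, then so is
$R(Z)\subset X$. The same holds for $R^t$.
\end{lem}
\begin{proof}
The sheaf $G_Z$ of Lemma~\ref{supp} belongs to $\dD_W^d$. A point $x$ lies in
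$\Supp\Phi(G_Z)$ if and only if $\Hom^{\ast}(G_Z,\Phi^{-1}(\oO_x))\neq0$,
i.e.\ if and only if $Z$ meets $R^t(x)$. Hence $R(Z)=\Supp\Phi(G_Z)$.
The argument for $R^t$ is the same.
\end{proof}

Each $R(w)$ is non-empty, so $R^t(X)=W$. Since $\dim W>d$,
Lemma~\ref{closed} implies $\dim X>d$. Therefore our hypotheses are
symmetric, and every statement below also applies to $\Phi^{-1}$.

\subsection{Good points}
\begin{defi}
A point $w\in W$ is \textit{good} if $R(w)$ is a single point, and
\textit{bad} otherwise. Good and bad points of $X$ are defined using $R^t$.
We denote the sets of good points by $W^{\good}$ and $X^{\good}$.
\end{defi}

Lemma~\ref{point} applies to $\Phi(\oO_w)$. If $w$ is good with
$R(w)=\{x\}$, then $\Phi(\oO_w)$ is a shift of $\oO_x$. So $x$ is good and
$R^t(x)=\{w\}$. This gives a bijection
$$\phi_0\colon W^{\good}\lr X^{\good},$$
and $R$ never relates a good point to a bad point. If $w$ is bad, then
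$R(w)$ is connected and is not a point. Hence it has positive dimension, and
\begin{align}\label{meet}
R(w)\mbox{ meets every hyperplane section of }X.
\end{align}

\begin{lem}\label{open}
Let $Z\subset W$ be closed of dimension at most $d$. Then
$Z\cap W^{\good}$ is open in $Z$.
\end{lem}
\begin{proof}
Let $w\in Z$ be good, and take a hyperplane section $H$ of $X$ which
does not contain $\phi_0(w)$. The set $R^t(H\cap R(Z))$ is closed by
Lemma~\ref{closed}, and does not contain $w$. By (\ref{meet}) it contains
all the bad points of $Z$.
\end{proof}

To show that good points exist, we use the following elementary lemma,
whose proof is given in Section~\ref{tech}.

\begin{lem}\label{flag}
Let $V$ be a variety, $A\subsetneq V$ a closed subset and $Z\subset A$ a
closed subvariety. Then there is a closed subvariety $Z'\subset V$ such that
$Z\subset Z'$, $\dim Z'=\dim Z+1$ and $Z'\not\subset A$.
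\end{lem}

\begin{prop}\label{exist}
Every closed subvariety $V\subset W$ with $\dim V>d$ contains a good point.
\end{prop}
\begin{proof}
If $Z\subset V$ is closed of dimension at most $d$, then $V\cap R^t(R(Z))$
is a closed subset of dimension at most $d$ which contains $Z$.
So Lemma~\ref{flag} gives closed subvarieties
$$Z_0\subset Z_1\subset\cdots\subset Z_d\subset V,\qquad \dim Z_i=i,$$
such that
\begin{align}\label{free}
Z_i\not\subset R^t(R(Z_{i-1}))\qquad(1\le i\le d).
\end{align}
We claim that for $0\le i\le d$ and a closed subset $T\subset X$ of
dimension at most $d$,
\begin{align}\label{claim}
Z_i\subset R^t(T)\quad\Longrightarrow\quad \dim T\ge i.
\end{align}
For $i=0$ this only says that $T$ is non-empty. Let $i\ge1$, and assume
(\ref{claim}) for $i-1$. The set $R^t(T)$ is the union of the closed sets
$R^t(T_j)$, where $T_j$ runs through the irreducible components of $T$.
Since $Z_i$ is irreducible, we may assume that $T$ is irreducible. Set
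$$T'=T\cap R(Z_{i-1}).$$
For $w\in Z_{i-1}$, the set $R(w)\cap T$ is non-empty and contained in $T'$.
Thus $Z_{i-1}\subset R^t(T')$, and $\dim T'\ge i-1$ by induction.
If $T'=T$, then $Z_i\subset R^t(R(Z_{i-1}))$, contrary to (\ref{free}).
So $T'$ is a proper closed subset of $T$, and (\ref{claim}) follows.

Now suppose that all the points of $Z_d$ are bad. Take a hyperplane section
$H$ of $X$ which contains no irreducible component of $R(Z_d)$.
Then $T=H\cap R(Z_d)$ has dimension at most $d-1$, while
$Z_d\subset R^t(T)$ by (\ref{meet}). This contradicts (\ref{claim}).
\end{proof}

\subsection{Good curves}
We call a curve $C\subset W$ \textit{good} if it contains a good point.
Since $d\ge 1$, Lemma~\ref{open} shows that a good curve has only finitely
many bad points. By Proposition~\ref{exist} there is a good point, so every
point of $W$ lies on a good curve. Hence
\begin{align}\label{dense}
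W^{\good}\subset W\mbox{ and }X^{\good}\subset X
\mbox{ are Zariski dense.}
\end{align}

\begin{prop}\label{curve}
Let $C\subset W$ be a good curve, and $\nu\colon\widetilde{C}\to W$ the map
from its normalization. Then there is a morphism
$\psi\colon\widetilde{C}\to X$ such that
$$(\nu(c),\psi(c))\in R\qquad\mbox{for all }c\in\widetilde{C}.$$
In particular $\psi(c)=\phi_0(\nu(c))$ whenever $\nu(c)$ is good.
\end{prop}
\begin{proof}
Below, ``almost all'' means ``all but finitely many''.

\medskip\noindent
\textit{Step 1. There is a curve $C'\subset X$ which contains
$\phi_0(C\cap W^{\good})$.}

Let $S\subset C$ be the finite set of bad points. Then
$\phi_0(C\setminus S)=R(C)\setminus R(S)$ is an infinite open subset of the
closed set $R(C)$. Choose a curve $C'\subset R(C)$ which meets it. Almost all
the points of $C'$ lie in $\phi_0(C\setminus S)$, so the closed set $R^t(C')$
contains infinitely many points of $C$. Hence $C\subset R^t(C')$, which
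proves Step 1.

\medskip\noindent
\textit{Step 2. Construction of $\psi$.}

Let $L$ be a very ample line bundle on $X$. We set
$$A=\mathbf{L}\nu^{\ast}\Phi^{-1}(L^{-1}|_{C'}),\qquad
B=\mathbf{L}\nu^{\ast}\Phi^{-1}(\oO_{C'}).$$
These are bounded above complexes on $\widetilde{C}$ with coherent cohomology.
A section $h\in H^0(X,L)$ gives a map $L^{-1}|_{C'}\to\oO_{C'}$, hence a map
$u_h\colon A\to B$ which depends linearly on $h$. For $c\in\widetilde{C}$ and
$w=\nu(c)$, the isomorphism (\ref{fiber}) identifies the transpose of
$H^j(u_h|_c)$ with the composition with $h$,
\begin{align}\label{comp}
\Hom(\oO_{C'},\Phi(\oO_w)[-j])\lr\Hom(L^{-1}|_{C'},\Phi(\oO_w)[-j]).
\end{align}
Suppose that $w$ is good, and write $\Phi(\oO_w)\cong\oO_x[m(w)]$, where
$x=\phi_0(w)\in C'$. Both sides of (\ref{comp}) vanish for $j>m(w)$. For
$j=m(w)$ they are one dimensional, and (\ref{comp}) is zero if and only if
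$h(x)=0$.

In particular $B|_c\neq0$ for uncountably many $c$, so some cohomology sheaf
of $B$ has positive rank. Let $m$ be the largest degree in which this happens.
For almost all $c$ we have $H^j(B|_c)=0$ for $j>m$, and $H^m(B|_c)$ is the
fiber of $\hH^m(B)$ at $c$. So $m(\nu(c))=m$ for almost all $c$, and
$\hH^m(B)$ has rank one. The same argument applies to $A$, and gives the same
integer $m$.

Let $M_A$ and $M_B$ be the quotients of $\hH^m(A)$ and $\hH^m(B)$ by their
torsion subsheaves. They are line bundles, and $u_h$ induces a section
$$s_h\in H^0(\widetilde{C},M_B\otimes M_A^{-1})$$
which is linear in $h$. We have shown that, for almost all $c$, the kernel of
$h\mapsto s_h(c)$ is the hyperplane of sections which vanish at
$\phi_0(\nu(c))$. Therefore the rational map from $\widetilde{C}$ to projective
space defined by the $s_h$ agrees at almost all points with $\phi_0\circ\nu$,
where $X$ is embedded by $L$. It extends to a morphism
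$\psi\colon\widetilde{C}\to C'\subset X$, and
\begin{align}\label{ratio}
\psi^{\ast}(h/h')=s_h/s_{h'}\qquad\mbox{if }h'|_{C'}\neq0.
\end{align}

\medskip\noindent
\textit{Step 3. We have $\psi(c)\in R(\nu(c))$ for every $c$.}

Set $w=\nu(c)$ and $x=\psi(c)$, and suppose that $x\notin R(w)$. The closed
set $R(w)$ contains at most one good point, while $C'$ contains infinitely
many. So $F=R(w)\cap C'$ is finite. Choose $h,h'\in H^0(X,L)$ which vanish at
no point of $F$, such that $h(x)=0$ and $h'(x)\neq0$.

The cone of $h\colon L^{-1}|_{C'}\to\oO_{C'}$ has support disjoint from
$R(w)=\Supp\Phi(\oO_w)$. Hence (\ref{comp}) is bijective for all $j$, i.e.\
$u_h|_c$ is a quasi-isomorphism. The cone of $u_h$ is bounded above with
coherent cohomology, so by Nakayama's lemma $u_h$ is a quasi-isomorphism over
$\oO_{\widetilde{C},c}$. Thus $s_h(c)\neq0$, and similarly $s_{h'}(c)\neq0$.
But the left hand side of (\ref{ratio}) vanishes at $c$, a contradiction.
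\end{proof}

For a good curve $C$, we denote by $\Gamma_C\subset W\times X$ the image of
$(\nu,\psi)$. It is a curve which is finite over $C$ and contained in $R$.
It contains $(w,\phi_0(w))$ for every good point $w\in C$.

\section{Construction of the birational map}\label{map}
\subsection{Fields of definition}
We fix a countable algebraically closed subfield $k\subset\CC$, and models of
$W$ and $X$ over $k$, such that
\begin{align}\label{base}
\phi_0(W^{\good}\cap W(k))\subset X(k).
\end{align}
To find $k$, start with a countable algebraically closed field of definition
$k_0$. Let $k_{i+1}$ be the algebraic closure of the field generated over $k_i$
by the coordinates of the countably many points in
$\phi_0(W^{\good}\cap W(k_i))$. Then $k=\bigcup_i k_i$ satisfies (\ref{base}).

\begin{lem}\label{field}
For every good point $w$, the pair $(w,\phi_0(w))$ lies on a closed subvariety
of $W\times X$ which is defined over $k$ and has dimension at most $n$.
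\end{lem}
\begin{proof}
Let $k\subset K\subset\CC$ be an algebraically closed field of finite
transcendence degree $r$ over $k$. We show by induction on $r$ that
\begin{align}\label{K}
\phi_0(W^{\good}\cap W(K))\subset X(K).
\end{align}
The lemma follows by taking $K$ to be the algebraic closure of $k(w)$,
for which $r\le n$.

The case $r=0$ is (\ref{base}). For $r\ge1$, choose an algebraically closed
field $k\subset K'\subset K$ of transcendence degree $r-1$ over $k$. Let
$w\in W(K)$ be good. By induction we may assume that $w\notin W(K')$. Then the
smallest closed subvariety defined over $K'$ which contains $w$ is a good curve
$C$. It has infinitely many $K'$-points, and only finitely many of them are bad.
By induction, $\Gamma_C$ contains infinitely many $K'$-points of $W\times X$.
It is their Zariski closure, so it is defined over $K'$. The fiber of
$\Gamma_C\to C$ over $w$ is therefore finite and defined over $K$. Since $K$ is
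algebraically closed, all its points are $K$-points. One of them is
$(w,\phi_0(w))$, so (\ref{K}) holds.
\end{proof}

\subsection{The graph}
\begin{prop}\label{graph}
There is a closed subvariety $\Gamma\subset W\times X$ such that
$$\{(w,\phi_0(w))\mid w\in W^{\good}\}\subset\Gamma\subset R.$$
\end{prop}
\begin{proof}
Call a point of $W$ \textit{generic} if it lies on no proper closed subset
defined over $k$. Such points exist because $k$ is countable. Take a curve
through a good point and a generic point. All but countably many of its points
are both good and generic. Let $w_1$ be one of them, and set
$\gamma_1=(w_1,\phi_0(w_1))$.

Let $\Gamma$ be the smallest closed subvariety of $W\times X$ which is defined
over $k$ and contains $\gamma_1$. The projection $p\colon\Gamma\to W$ is
surjective, so $\dim\Gamma=n$ by Lemma~\ref{field}. The locus where $p$ is not
\'etale is a proper closed subset of $\Gamma$ defined over $k$. Hence $p$ is
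\'etale at $\gamma_1$.

First we show that
\begin{align}\label{inside}
\Gamma_C\subset\Gamma\qquad\mbox{for every curve }C\subset W
\mbox{ through }w_1.
\end{align}
There are countably many closed subvarieties of $W\times X$ defined over $k$,
and $C$ has uncountably many good points. By Lemma~\ref{field}, some such
subvariety $\Gamma'$ with $\dim\Gamma'\le n$ contains infinitely many points
of $\Gamma_C$, hence all of $\Gamma_C$. In particular $\gamma_1\in\Gamma'$, so
$\Gamma\subset\Gamma'$. Comparing dimensions gives $\Gamma=\Gamma'$, which
proves (\ref{inside}). Every good point lies on a curve through $w_1$, so the
first inclusion of the proposition follows.

For the second inclusion, let $\gamma\in\Gamma$. Choose a curve
$D\subset\Gamma$ through $\gamma_1$ and $\gamma$, and let
$\mu\colon\widetilde{D}\to\Gamma$ be the map from its normalization.
Since $p$ is \'etale at $\gamma_1$, the image $C=p(D)$ is a curve through $w_1$.
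Let $\nu$ and $\psi$ be as in Proposition~\ref{curve}, and write
$p\circ\mu=\nu\circ\pi$ with $\pi\colon\widetilde{D}\to\widetilde{C}$.
By (\ref{inside}) we have a second morphism
$$\mu'=(\nu,\psi)\circ\pi\colon\widetilde{D}\lr\Gamma,$$
and $p\circ\mu'=p\circ\mu$. Take $b\in\widetilde{D}$ with $\mu(b)=\gamma_1$.
Since $w_1$ is good, Proposition~\ref{curve} gives $\mu'(b)=\gamma_1$.
As $p$ is \'etale at $\gamma_1$, the morphisms $\mu$ and $\mu'$ agree near $b$,
hence everywhere. Therefore $\gamma\in\Gamma_C\subset R$.
\end{proof}

\section{Reconstruction up to flops}\label{proofs}
\subsection{Proof of Theorem~\ref{general}}
We prepare two lemmas. The first one uses Serre duality in the same way
as~\cite{BO2} and~\cite{Ka}.

\begin{lem}\label{trivial}
In the situation of Theorem~\ref{general}, suppose that $W$ and $X$ are
Gorenstein of the same dimension $n$. Then $K_X\cdot C=0$ for every $w\in W$
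and every curve $C\subset R(w)$.
\end{lem}
\begin{proof}
Set $Q=\Phi(P_w)$. For $x\in X$ we have
$$\Hom^{\ast}(Q,\oO_x)\cong\Hom^{\ast}(P_w,\Phi^{-1}(\oO_x)).$$
This space is finite dimensional, so $Q$ is perfect by (\ref{fiber}).
By Lemma~\ref{supp} and (\ref{sym}), we also have $\Supp(Q)=R(w)$.

By Serre duality, the functor $E\mapsto\Hom(P_w,E)^{\vee}$ on $\dD_W^d$ is
represented by $P_w\otimes\omega_W[n]\cong P_w[n]$. Similarly
$E\mapsto\Hom(Q,E)^{\vee}$ on $\dD_X^d$ is represented by $Q\otimes\omega_X[n]$.
Yoneda's lemma gives $Q\otimes\omega_X\cong Q$. Choose a cohomology sheaf of $Q$
whose support contains $C$, pull it back to the normalization of $C$, and
divide by the torsion. We obtain a non-zero vector bundle which is isomorphic
to its tensor product with the pull-back of $\omega_X$. Taking degrees gives
$K_X\cdot C=0$.
\end{proof}

\begin{lem}\label{pure}
Let $\phi\colon W\dashrightarrow X$ be a birational map of normal
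$\mathbb{Q}$-factorial projective varieties of dimension $n$. Suppose that it
restricts to an isomorphism $U\to V$ of open subsets whose complements have
dimension at most $e$. If $n\ge 2e+2$, then $\phi$ is an isomorphism.
\end{lem}
\begin{proof}
Let $Z$ be the normalization of the graph of $\phi$. The exceptional loci of
$Z\to W$ and $Z\to X$ map finitely to $(W\setminus U)\times(X\setminus V)$,
so they have dimension at most $2e\le n-2$. Since $W$ and $X$ are
$\mathbb{Q}$-factorial, these loci have pure codimension one if they are
non-empty~\cite[Corollary 2.63]{KM}. Hence they are empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
(i) Let $\Gamma$ be as in Proposition~\ref{graph}, with projections $p$ to $W$
and $q$ to $X$. The fiber of $p$ or $q$ over a good point is a single point.
By (\ref{dense}), both projections are surjective and generically finite of
degree one. So $\phi=q\circ p^{-1}$ is a birational map.

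Since $W$ and $X$ are normal, Zariski's main theorem shows that $p$ and $q$ are
isomorphisms over neighborhoods of the good points. Hence $\phi$ restricts to an
isomorphism $U\to V$ of open subsets with $W^{\good}\subset U$ and
$X^{\good}\subset V$, and it agrees with $\phi_0$ on $W^{\good}$.
By Proposition~\ref{exist}, no irreducible component of $W\setminus U$ or of
$X\setminus V$ has dimension greater than $d$.

(ii) Let $p$ and $q$ now denote the projections from the normalization $Z$ of
$\Gamma$, and set $\Delta=p^{\ast}K_W-q^{\ast}K_X$. If a curve in $Z$ is
contracted by $p$ to $w$, then its image in $X$ lies in $R(w)$, because
$\Gamma\subset R$. By Lemma~\ref{trivial}, $\Delta$ is numerically trivial on
the fibers of $p$. Since $X$ has canonical singularities,
$$p_{\ast}\Delta=p_{\ast}(K_Z-q^{\ast}K_X)\ge0.$$
The negativity lemma~\cite[Lemma 3.39]{KM} says that a Cartier divisor $\Delta$
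is effective if $-\Delta$ is $p$-nef and $p_{\ast}\Delta$ is effective.
So $\Delta\ge0$. The same argument for $\Phi^{-1}$ gives $\Delta\le 0$.

(iii) This follows from (i) and Lemma~\ref{pure}.
\end{proof}

\subsection{Proofs of Theorem~\ref{result} and Corollary~\ref{bps}}
We use the following known facts on smooth projective 3-folds.
\begin{itemize}
\item[(a)] A K-equivalence is a composition of flops~\cite[Section 4]{Ka},
and a flop of a smooth 3-fold is smooth~\cite{Ko}. Every birational map of
Calabi-Yau 3-folds is a K-equivalence.
\item[(b)] For a flop $W\to Y\leftarrow X$, the integral functor with kernel
$\oO_{W\times_Y X}$ is an equivalence $D(W)\to D(X)$~\cite{Br}, \cite{Ch}.
\end{itemize}
The kernels of the functor in (b) and of its inverse are supported on
$W\times_YX$, and the exceptional loci are one dimensional. So this functor
restricts to an equivalence $\dD_W\to\dD_X$, as observed in~\cite{To}.
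Its associated birational map is the given flop.

\begin{proof}[Proof of Theorem~\ref{result}]
The ``if'' part follows from (b). Conversely, an equivalence $\dD_W\to\dD_X$
gives a K-equivalence $\phi$ by Theorem~\ref{general}. If $\dim W\ge4$, then
$\phi$ is an isomorphism by Theorem~\ref{general} (iii). If $\dim W=3$, we
apply (a). Finally let $\dim W=2$. Over a smooth variety, a prime divisor is
exceptional if and only if its discrepancy is positive. So neither $\phi$ nor
$\phi^{-1}$ contracts a divisor, and Lemma~\ref{pure} with $e=0$ shows that
$\phi$ is an isomorphism. The last assertion now follows from (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bps}]
The equality of invariants holds for every birational map of Calabi-Yau 3-folds
by~\cite[Theorem 1.4]{To}, so it holds for the map $\phi$ constructed above.

Let $\Phi$, $\Phi'$ be autoequivalences of $\dD_X$, with birational maps $\phi$,
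$\phi'$. Take any non-empty open set $U\subset X$ on which $\phi$ is an open
immersion. By (\ref{dense}), we can choose a point of $U$ which is good for
$\Phi$, and a point of $U$ whose image under $\phi$ is good for $\Phi'$.
On a curve through these two points, all but finitely many points have both
properties, by Lemma~\ref{open}. So there is a dense set of points $w$ for which
$\Phi'\Phi(\oO_w)$ is a shift of $\oO_{\phi'\phi(w)}$. Hence the birational map
of $\Phi'\circ\Phi$ is $\phi'\circ\phi$. The same argument applies to
equivalences between different varieties, and surjectivity follows from (a)
and (b).
\end{proof}

\begin{rmk}\label{sharp}
Theorem~\ref{general} (i) fails for $d=\dim W$ by~\cite{BC}. It also fails for
$d=0$. Indeed $\dD_X^0$ is a direct sum, over the points of $X$, of categories
which depend only on the complete local rings. So for smooth $X$ it depends
only on $\dim X$. Part (iii) fails for $\dim W=2d+1$, because the standard flop
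of $\mathbb{P}^d$ with normal bundle $\oO(-1)^{\oplus(d+1)}$ gives a derived
equivalence~\cite{BO1} which preserves $\dD^d$.
\end{rmk}

Finally we show that our equivalences need not come from the whole derived
category, so that the theorems cannot be obtained by first extending $\Phi$
and then applying~\cite{Or}. Twisting by a divisor which exists only near a
given curve is a known device in curve counting (cf.~\cite{To2}). Here we
choose one such divisor for all curves at once.

\begin{exam}\label{nonFM}
Let $X$ be smooth and projective of dimension $n\ge2$, and let
$z_1,\dots,z_n$ be local coordinates at a point $x$. Suppose that these data
are defined over a countable field $k$. Take a power series
$f=\sum_{m\ge1}f_m$, where $f_m$ is homogeneous of degree $m$ in the $z_i$,
such that all the coefficients of all the $f_m$ are algebraically independent
over $k$.

The series $f$ vanishes on no branch at $x$ of an algebraic curve. Indeed such
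a branch is given by $z(t)=vt^r+\cdots$, with $v\neq 0$ and with coefficients in
a finitely generated extension $K$ of $k$. If $f(z(t))=0$, then the coefficient
of $t^{rm}$ expresses $f_m(v)$ as a $K$-linear combination of the coefficients
of $f_1,\dots,f_{m-1}$. So the coefficients of $f_1,\dots,f_N$ satisfy $N$
independent linear relations over $K$. This is impossible when $N$ exceeds the
transcendence degree of $K$ over $k$.

Let $Z\subset X$ be a Cohen-Macaulay closed subscheme of pure dimension one
which contains $x$. Then $f$ is a non-zero divisor in $\widehat{\oO}_{Z,x}$ and
generates an ideal of finite colength. So it defines an invertible ideal sheaf
$I_Z\subset\oO_Z$ which is trivial away from $x$. These line bundles are
compatible with restriction. Every sheaf $E$ of dimension at most one is an
$\oO_Z$-module for some such $Z$, for instance for a complete intersection.
Hence $E\mapsto E\otimes I_Z$ is an exact autoequivalence of the category
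$\Coh_{\le1}(X)$ of these sheaves. It induces an autoequivalence $\Phi$ of
$\dD_X\cong D^b(\Coh_{\le1}(X))$.

Let $C_1$ and $C_2$ be smooth complete intersection curves of the same type,
with $x\in C_1$ and $x\notin C_2$. Then $\oO_{C_1}$ and $\oO_{C_2}$ have the
same class in the Grothendieck group of $X$, but
$\chi(\Phi(\oO_{C_1}))<\chi(\Phi(\oO_{C_2}))$. So $\Phi$ is not the restriction
of any exact functor $D(X)\to D(X)$.
\end{exam}

\section{Some technical lemmas}\label{tech}
\subsection{Proof of Lemma~\ref{supp}}
\begin{proof}
(i) All three spaces vanish if $x\notin\Supp(E)$. Suppose that $x\in\Supp(E)$.
The first space is non-zero by (\ref{fiber}) and Nakayama's lemma. The complex
$P_x^{\vee}\otimes E$ is supported at $x$, and is non-zero by Nakayama's lemma.
So $\Hom^{\ast}(P_x,E)\neq 0$. Since $P_x$ is an iterated extension of shifts of
$\oO_x$, we also have $\Hom^{\ast}(\oO_x,E)\neq0$.

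(ii) Let $i\colon Z\to X$ be the inclusion, where $Z$ has the reduced structure.
Embed $X$ in $\mathbb{P}^N$, and set
$G_Z=\bigoplus_{j=0}^N i_{\ast}\oO_Z(-j)$. The implication from right to left is
clear. Suppose that $\Hom^{\ast}(G_Z,E)=0$. The complex $F=i^!E$ is bounded below
with coherent cohomology, and $H^{\ast}(Z,F(j))=0$ for $0\le j\le N$. The exact
Koszul complex of the homogeneous coordinates extends this vanishing to all $j$.
If $F$ were non-zero, its lowest cohomology sheaf would have a non-zero section
after a large twist, a contradiction. So $F=0$. For $x\in Z$ we obtain
$\Hom^{\ast}(\oO_x,E)=\Hom^{\ast}_Z(\oO_x,F)=0$, and $x\notin\Supp(E)$ by (i).
\end{proof}

\subsection{Proof of Lemma~\ref{point}}
\begin{proof}
The object $E$ is non-zero and indecomposable, so its support is non-empty and
connected. Suppose that it is $\{x\}$. Let $a$ and $b$ be the lowest and highest
degrees in which $E$ has cohomology. There is a non-zero map
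$\hH^b(E)\to\oO_x\to\hH^a(E)$, since these sheaves have finite length.
The composition
$$E\lr\hH^b(E)[-b]\lr\hH^a(E)[-b]\lr E[a-b]$$
is non-zero on $\hH^b$. Hence $a=b$. The composition is then a non-zero
endomorphism of $E$, so it is an isomorphism. It factors through $\oO_x[-b]$,
and therefore $E\cong\oO_x[-b]$.
\end{proof}

\subsection{Proof of Lemma~\ref{flag}}
\begin{proof}
The local ring $\oO_{V,Z}$ is a domain of dimension $r\ge1$. Choose a non-zero
element $f_1$ in the ideal of $A$, and complete it to a system of parameters
$f_1,\dots,f_r$. Let $\mathfrak{p}$ be a minimal prime over $(f_2,\dots,f_r)$.
Its height is at most $r-1$, so it is not the maximal ideal and does not contain
$f_1$. Since $\oO_{V,Z}/(\mathfrak{p},f_1)$ is Artinian, the ring
$\oO_{V,Z}/\mathfrak{p}$ has dimension one. The subvariety $Z'$ defined by
$\mathfrak{p}$ has the required properties.
\end{proof}

\end{document}
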